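\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\ii}{\mathrm i}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nit}{\noindent}
\newcommand{\pf}{\nit Proof: }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\step}[1]{\medskip\nit{\bf #1}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\Large\bf Robustly Aperiodic Mather Sets:\\ a Counterexample to Ma\~n\'e's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
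\maketitle

\begin{abstract}
We construct a smooth potential $V_0$ on a torus of large dimension with the following property. For every $V$ in a $C^{10}$ neighborhood of $V_0$ and every cohomology class in an open ball, the Mather set of $\frac12|p|^2+V(x)$ contains no periodic orbit. This disproves both forms of Ma\~n\'e's conjecture in the $C^k$ topology for $10\le k\le\infty$. On the same ball the effective Hamiltonian depends on one coordinate only.
\end{abstract}

\section{Introduction}

For $V\in C^2(\T^d)$ and $P\in\R^d$, the effective Hamiltonian $\overline H_V(P)$ of Lions, Papanicolaou and Varadhan \cite{LPV} is the only constant for which
\begin{equation}\label{cell}
\tfrac12|P+Dv|^2+V(x)=\overline H_V(P)
\end{equation}
has a viscosity solution on $\T^d$. Equivalently, $-\overline H_V(P)$ is the least average of $\frac12|\dot x|^2-V(x)-P\cdot\dot x$ over the invariant probability measures of the Euler--Lagrange flow \cite{Mat}. The closure of the union of the supports of the minimizing measures is the Mather set $\widetilde{\mathcal M}_{P,V}$.

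When $d=2$ and $\overline H_V(P)>\max V$, a rational normal to the level curve at $P$ forces the Mather set to consist of periodic orbits \cite{Ba}. Yu \cite{Yu} used these orbits to show that, for generic $V\in C^k(\T^2)$, $\overline H_V$ is locally a function of one variable on a dense open set. Behind this result lies the question whether minimizing measures are generically periodic in every dimension. Ma\~n\'e formulated it in two ways. We follow the statements in \cite{M2}. Let $L$ be a Tonelli Lagrangian on a closed manifold.

\medskip
\nit{\bf $\bullet$ Strong form} \cite{Man2}. For a residual set of $f\in C^\infty$, the Mather set of $L+f$ is one periodic orbit (possibly an equilibrium).

\medskip
\nit{\bf $\bullet$ Weak form} \cite{Man1}. For a residual set of $f\in C^\infty$, this holds for a dense open set of cohomology classes.

\medskip
The same questions are asked in $C^k$. Massart \cite{M1} proved the weak form on surfaces. Figalli and Rifford \cite{FR} closed Aubry sets by $C^2$-small potentials under regularity assumptions on a critical subsolution. Contreras \cite{Co} closed hyperbolic Ma\~n\'e sets and, using \cite{CFR}, obtained the strong form on surfaces in $C^2$. In the other direction, Massart \cite{M2} suggested that the strong form should fail for $k>2$, and showed that one natural way of proving it fails in $C^4$. Robustly non-periodic optimization is known for certain shift spaces \cite{HJXZ}. We know of no earlier counterexample for a Tonelli Lagrangian.

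\begin{theo}\label{main}
There exist $d$, $V_0\in C^\infty(\T^d)$ and $\epsilon_0>0$ such that, whenever $\|V-V_0\|_{C^{10}}<\epsilon_0$ and $|P-e_1|<\epsilon_0$:

(1) $\widetilde{\mathcal M}_{P,V}$ contains no periodic orbit and no equilibrium;

(2) $\overline H_V(P)=f_V(P\cdot e_1)$ for a convex function $f_V$.
\end{theo}

Taking $L=\frac12|\dot x|^2-\dot x_1$ and $L=\frac12|\dot x|^2$ respectively, we get

\begin{cor}
The strong and the weak form of Ma\~n\'e's conjecture are false in $C^\infty$ and in $C^k$ for every $k\ge10$.
\end{cor}

By (2), the degeneracy found in \cite{Yu} occurs here with a rational normal, although no periodic orbit is responsible for it. The dimension is very large and we do not estimate it. The theorem makes no assertion about low dimensions or about $k<10$.

The proof is a renormalization argument. A periodic list of elementary symplectic maps, called a program, acts on points $b+\xi$, where $b$ is a string of bits and $\xi$ is small. The bits return after $M$ passes through the list. Meanwhile $\xi$ moves slowly and, once magnified, performs the same program. So the period of a periodic minimizer would be divisible by every power of $M$.

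The difficulty is that magnification amplifies perturbations. We mask the bits so that the averaged effect of a perturbation lies in a fixed finite-dimensional space. We then steer the slow motion by a control which is insensitive to that space and whose orbits are global minimizers.

Several ideas come from other fields. Self-simulation through the recursion theorem is used by G\'acs \cite{Ga} and by Durand, Romashchenko and Shen \cite{DRS}. Masking a circuit against an observer of a few wires follows Ishai, Sahai and Wagner \cite{ISW}. Cancelling systematic errors by a longer control is the principle of composite pulses and ensemble control \cite{LK}. Approximation by shears is in the spirit of Anders\'en \cite{An}.

\medskip
\nit{\bf Notation and terminology:}

\medskip
\nit$\bullet$ We identify $\C$ with $\R^2$ and put $\|z\|=\max_j|z_j|$ for $z\in\C^D$.

\medskip
\nit$\bullet$ A diffeomorphism of configuration space acts on phase space by its cotangent lift. The {\it kick} by a function $f$ adds $\nabla f$ to the momentum and $f$ to the action. The {\it flight} is $F(\xi,\eta)=(\xi+\eta,\eta)$.

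\medskip
\nit$\bullet$ A {\it chain} is a family of functions $h_s:X\times X\to\R\cup\{+\infty\}$, $s\in\Z/N$. The action of a configuration $(z_s)$ is $\sum h_s(z_s,z_{s+1})$. Periods are always multiples of $N$. A {\it periodic ground state} has finite and least mean action among all periodic configurations. We freely subtract a constant from each $h_s$.

\section{Preliminary}

\subsection{Minimizing orbits}

We use three standard facts; see \cite{Fa,Mat}.

\medskip
\nit{\bf $\bullet$ Property 1.} We have $\min V\le\overline H_V(P)-\frac12|P|^2\le\max V$. The subdifferential $\partial\overline H_V(P)$ is the set of rotation vectors of minimizing measures.

\medskip
\nit{\bf $\bullet$ Property 2.} If $v$ solves (\ref{cell}), the integral of $\frac12|\dot x|^2-V-P\cdot\dot x+\overline H_V(P)$ along a curve is at least the increment of $v$, with equality on orbits of the Mather set. If $\overline H_V(P)>\max V$, the same holds for the Jacobi action
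$$
\int\sqrt{2(\overline H_V(P)-V)}\,|dx|-P\cdot dx .
$$

\nit{\bf $\bullet$ Property 3 (Weierstrass).} Consider a Lagrangian $\frac12|\dot z-Z(t,z)|^2+U(t,z)$. Suppose that its flow carries the graph of $dv_0$ to graphs of $dv_t$ over a tube, with $v_t$ normalized by the action along orbits. Then a path in the tube has action
$$
v_1(z(1))-v_0(z(0))+\frac12\int_0^1|\dot z-Z-\nabla v_t|^2dt .
$$

\subsection{Signals and gates}

A {\it signal} is a vector field $Z$ on $\C^D$ with a single nonzero component $Z_j$. It is a {\it translation} if $Z_j=c$, and a {\it shear} if $Z_j=cz_i^2$ or $c\bar z_i^2$ with $i\ne j$. Here $c\in\{1,\ii\}$. We call $j$ the target and $i$ the source. For $w\in\C$, let $S_Z^w$ be the lift of $z\mapsto z+wZ(z)$. It is affine in $(w,\bar w)$, and $S_Z^wS_Z^{w'}=S_Z^{w+w'}$. Conjugating it by a rotation of the target rotates $w$.

Write a point near $\{0,1\}^D\subset\C^D$ as $b+\xi$. A {\it gate} transforms the bits $b$ and applies a symplectic map to $(\xi,\eta)$. Given a small $\kappa_0>0$, there are four kinds.

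\begin{itemize}
\item[(G1)] The identity, a NOT, controlled NOT or Toffoli operation on the bits, or a {\it test}. A test changes no bit but is legal only if a specified bit is $0$. The symplectic map is $F$.
\item[(G2)] Multiplication of one $\xi_j$ by a complex number within $\kappa_0$ of $1$, followed by $F$. The number may depend on one bit.
\item[(G3)] A {\it mass gate}: the kick by $\frac\mu2|\xi_j|^2$, $0\le\mu\le\kappa_0$, followed by $F$.
\item[(G4)] A {\it signal gate}: $F^{k+1}S_Z^wF^{-k}$, where $k\ge0$ and $|w|(1+k)^3\le\kappa_0$.
\end{itemize}

Only (G1) changes bits, and a gate involves at most three coordinates. A pair $(b+\xi,b'+\xi')$ is a {\it legal transition} if $b$ is legal and $b'$ is its image. Its {\it size} is $\max(\|\xi\|,\|\xi'\|)$. On legal transitions of size at most $\frac14$, the gate has a generating function
\begin{equation}\label{h0}
h^0_b(\xi,\xi')=\tfrac12\big(1+O(\kappa_0(\|\xi\|+\|\xi'\|))\big)\,|\xi'-f(\xi)|^2+\tfrac\mu2|\xi_j|^2 .
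\end{equation}
Here $f$ is the identity, the multiplication, or $\xi\mapsto\xi+wZ(\xi)$, and $\mu=0$ except in (G3). For (G4), note that the map preserves the zero section and differs from $F$ by a constant or by a quadratic form with coefficients $O(\kappa_0)$. We call $\xi'-f(\xi)$ the {\it jump}.

\subsection{A control system in $\C^4$}

Let $Z_a$ run over the signals of $\C^4$, and consider
\begin{equation}\label{slow}
H_u=\tfrac12|p|^2-\tfrac12|z|^2+\sum_au_a\,p\cdot Z_a,\qquad
L_u=\tfrac12\Big|\dot z-\sum_au_aZ_a\Big|^2+\tfrac12|z|^2 .
\end{equation}
For a control $u(t)$, $0\le t\le1$, let $\phi_t$ be the flow, and let $X_t(z)$ be the position component of $\phi_t(z,0)$.

An {\it error} is a polynomial
$$
e=\sum_{j=1}^4\big(e_{0,j}(z_j,p_j)+k_j|z_j|^4\big)+\sum_au_ae_a+\sum_{a\ \rm shear}u_a^2e'_a .
$$
Here $e_{0,j}$ is a quadratic form. For a translation with target $j$, $e_a$ is a linear form in $(z_j,p_j)$. For a shear, $e_a$ and $e_a'$ are a cubic and a quartic form in $(z,p)$. Let $\cE$ be the space of errors. The {\it sensitivity} to $e$ is the function
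$$
I^e=\int_0^1e(u(t),\phi_t)\,dt
$$
of the initial condition.

The {\it trivial} errors are $\{Y,H_u\}+\lambda e^*$, where $Y=\sum Y_j(z_j,p_j)$ is a sum of quadratic forms and
$$
e^*=\sum_{a\ \rm shear}u_a\,p\cdot Z_a-\sum_{a\ \rm translation}u_a\,p\cdot Z_a .
$$
They are the images of $H_u$ under the derivations $\{Y,\cdot\}+\lambda(\deg-2)$ of the Poisson bracket.

Let $\pr_je$ consist of $e_{0,j}$ and the two $e_a$ of the translations with target $j$. The map $(Y_j,\lambda)\mapsto\pr_j(\{Y,H_u\}+\lambda e^*)$ is injective. Indeed, a derivation in its kernel kills $p_j$ and $|p_j|^2-|z_j|^2$, hence also $z_j$, and its trace on these linear functions is $-4\lambda$. Fix a complement $\mathcal C$ of the image, the same for all $j$, and put
\begin{equation}\label{E0}
\cE_0=\{e\in\cE:\ \pr_1e\in\mathcal C,\ \ \pr_je\in\mathcal C+\R\,\pr_je^*\ \text{ for }j=2,3,4\}.
\end{equation}
This space contains no nonzero trivial error.

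Fix an even $K\ge4$, a nonempty set $\cB\subset\{0,1\}^4$ and an injection $\beta:\cB\to\{0,1\}^4$. Suppose that $\phi_1$ is close to $(b+\xi,p)\mapsto(\beta(b)+\xi+p,p)$ near each $(b,0)$, $b\in\cB$. Let $W_b(\xi,\xi')$ be the action of the corresponding orbit from $b+\xi$ to $\beta(b)+\xi'$. The {\it data} of the control are the $K$-jets of $(W_b)_{b\in\cB}$ at $0$ and, for $e$ in a basis of $\cE_0$, the $K$-jets of $I^e$ at the points $(b,0)$. Each of these collections is taken modulo one constant common to all $b$. Put
$$
\Omega(\xi,\xi')=c_0(|\xi|^2+|\xi'|^2)^{K/2},\qquad W^*=\tfrac12|\xi'-\xi|^2+\Omega .
$$
The next two results are proved in the appendix.

\begin{lem}\label{pot}
There is a smooth family of potentials $U^\lambda(t,z)$, polynomial in $z\in\C^4$ and compactly supported in $0<t<1$, with the following properties. The parameter $\lambda=(\lambda_b)_{b\in\cB}$ ranges over all $K$-jets near that of $\frac12|\xi'-\xi|^2$. The generating function of $\frac12|\dot z|^2+U^\lambda$ has $K$-jet $\lambda_b$ at $(b,b)$. For this system $DX_t(b)$ is invertible for all $t$.
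\end{lem}

\begin{prop}\label{control}
Let $J\ge1$ and let $c_0>0$ be small. There is $C_0$ such that, for every small $\delta>0$, there exist $c_1\in(0,1)$, a closed ball $\Lambda$ of data centered at $(W^*,0)$, and controls $u^\lambda$, $\lambda\in\Lambda$, with these properties.

(a) $u^\lambda$ is a finite sum of pulses, each on a single signal. The pulse shapes are fixed piecewise polynomial $C^{J+1}$ functions with rational coefficients and knots, and with disjoint compact supports in $(0,1)$. The amplitudes depend continuously on $\lambda$.

(b) The data of $u^\lambda$ differ from $\lambda$ by at most a tenth of the radius of $\Lambda$. Each $W_b$ is defined for $|\xi|,|\xi'|\le4\delta$, with derivatives of order $K+1$ bounded by $C_0$.

(c) Each $X_t$ embeds $\bigcup_{b\in\cB}\overline B(b,2\delta)$, and $X_1(\overline B(b,2\delta))\subset B(\beta(b),3\delta)$.

(d) Every path with action at most $\max_bW_b(0,0)+c_1$ satisfies $z(t)\in X_t(B(b,\delta))$ for one $b\in\cB$ and all $t$.
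\end{prop}

\section{Proof of Theorem \ref{main}}

Let $C_1\ge100$ be the absolute constant chosen in Step 2 of Lemma \ref{renorm}. Put $\theta=1/4002$, and fix $J$ and an even $K$ with
$$
\theta J\ge C_1+50,\qquad 5(K-11)\ge C_1+30 .
$$
Apply Proposition \ref{control} to the finitely many pairs $(\cB,\beta)$. Take $c_0$ so small that $W^*$ is in the range of Lemma \ref{pot}, and then $\delta$ small compared with $c_0/(1+C_0)$. Let $a_0\ge1$ bound the $C^{J+1}$ norms of all the controls. Take $\kappa_0$ so small that, for every gate on $\C^4$, the jets of $h^0_b+\Omega$ lie in the range of Lemma \ref{pot} and within half the radius of $\Lambda$ from $W^*$.

The last parameter is a large integer $\ell$. The program will have $N$ gates on $\C^D$, where $\ell\le D\le N\le\ell^C$ and $4\mid D$. The letter $C$ denotes constants independent of $\ell$.

\subsection{The program}

\nit{\bf Counters.} Choose $m\asymp\ell^{J+1}$ with $4\mid m$ and $m-1$ prime. Put $q=m(m-1)(m-2)$ and $J'=30J$. The bits are divided into registers $R_0,\dots,R_{2000}$ and {\it work bits}. Starting from the least significant end, $R_0$ consists of
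\begin{itemize}
\item $J'$ digits in base $q$ (each stored in binary) and $\ell$ binary digits, together called the {\it coin digits};
\item $\ell$ binary {\it mask digits};
\item $3\ell$ further binary digits.
\end{itemize}
Coin and mask digits are called {\it low}. So $R_0$ counts modulo $M_0=q^{J'}2^{5\ell}$. The other registers count modulo distinct primes $M_i\in(M_0,2^{2000}M_0)$. Let $M=\prod M_i$.

A pass through the program is a {\it round}. Each round adds $(M/M_i)^{-1}\bmod M_i$ to $R_i$, so that $n\equiv\sum R_iM/M_i \pmod M$ in round $n$. We pad the program so that $N$ is a power of two, and put
$$
T=M/N,\qquad \rho=T^{-10},\qquad r=T^{-5},\qquad \eps=T^{-C_1}.
$$
Thus $N^C=T^{o(1)}$. The rounds $sT\le n<(s+1)T$ form {\it slot} $s$.

If $y$ is the number formed by the low digits, write $n=n_0+yM/M_0$. The integers with a given $n_0$ form a {\it bundle}. On a bundle the low digits take all their values independently, and the other digits are constant. Its diameter is at most $2^{-3\ell}M\le T^{1-\theta}$.

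\medskip
\nit{\bf Coins.} The sum modulo $q$ of the base $q$ digits labels an element $\sigma$ of $PGL_2(\mathbb F_{m-1})$. This group has order $q$ and acts $3$-transitively on $\{1,\dots,m\}$. Let $Q=2^{\lfloor\ell/J'\rfloor}$. The parities of disjoint groups of $J'$ binary coin digits are the binary digits of an element $g\in\Z/Q$.

\medskip
\nit{\bf Phasors.} In Section 3.2 we assign to each signal $a$ of $\C^D$ an $N$-periodic function $u_a(t)$ with $\|u_a\|_{C^{J+1}}\le a_0$. There are $Q$-th roots of unity $\zeta_1,\dots,\zeta_m$, each a function of $n_0$ and of at most $J$ low bits specified by its index, such that
\begin{equation}\label{phasor}
\Big|a_0\sum_l\zeta_l-u_a(n/T)\Big|\le N^CT^{-\theta J},\qquad\sum_l\zeta_l^2=0 .
\end{equation}
To see this, expand the Taylor polynomial of $u_a$ of degree $J-1$ at $n_0/T$ in the bits of $y$. This gives $O(\ell^J)$ terms of modulus at most $a_0$, each involving at most $J$ bits. Any $x\in\C$ with $|x|\le2$ is a sum of two unit vectors. Rounding these to $Q$-th roots gives
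$$
x=\zeta+\zeta'+(1-e^{2\pi\ii/Q})x',\qquad|x'|\le2 .
$$
Since $Q$ exceeds a fixed power of $T$, boundedly many iterations write each term, divided by $2a_0$, as a sum of boundedly many roots up to an error $T^{-\theta J}$. Finally replace each root $\zeta$ by $\zeta,\zeta,\ii\zeta,-\ii\zeta$, and pad with copies of $1,-1,\ii,-\ii$.

\medskip
\nit{\bf Masked rotations.} Give each work bit $k$ a set $A_k$ of mask digits which has more than $30J$ elements outside the union of any $120$ other such sets. Graphs of polynomials of bounded degree over a prime field of size about $\sqrt\ell$ will do. The parity $\mu_k$ of the digits in $A_k$ is the {\it mask} of $k$.

Suppose that a reversible circuit computes $x\in\Z/Q$ in the work bits, using register bits only as controls. The operation $\mathrm{Rot}_j(x)$ is the following.
\begin{enumerate}
\item Add its mask to every work bit.
\item Run the circuit on the masked bits. To perform $x_k\mapsto x_k+x_ux_v$, write each work bit among $x_u,x_v$ as its stored value plus its mask, expand the product, and add the monomials to bit $k$ one at a time.
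\item {\it Open} the output bits one at a time: remove the mask, use the bit to control gates (G2), and restore the mask. In total, multiply $\xi_j$ by $e^{2\pi\ii x/Q}$.
\item Undo 2 and 1.
\end{enumerate}

In our circuits, once $n_0$ and the coin digits are fixed, all unmasked values depend on at most $J$ mask digits. This has the following consequence.

\medskip
\nit{\bf (M)} {\it Consider a step after the masks are put on and before they are taken off, and at most $110$ bits, including a work bit that is not open. Fix $n_0$ and the coin digits. Then there are $J$ mask digits, avoiding any $19J$ prescribed ones, such that the parity of the given bits equals the parity of these digits plus a quantity independent of them.}

\medskip
Indeed, let $k$ be the bit being modified in 2 if it is among the given bits. Otherwise let $k$ be any given work bit that is not open. Choose the digits in $A_k$. Avoid the sets of the other given work bits and of the two current controls, the digits that are themselves given or are controls, the $J$ digits just mentioned, and the prescribed ones.

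\medskip
\nit{\bf Frequencies.} Choose $\alpha\in(M_0/M)\Z^D$ such that
\begin{equation}\label{dioph}
\mathrm{dist}(M'\alpha\cdot\nu,\Z)\ge T^{-1/10}
\end{equation}
for all $\nu\in\Z^D$ with $0<|\nu|_1\le40$ and all products $M'$ of at most $111$ distinct moduli. A random $\alpha$ violates each of these $N^C$ conditions with probability $O(T^{-1/10})$, so a choice exists. Note that $M'\le T^{1/10}$, and that $n\alpha\bmod\Z^D$ is constant on bundles.

\medskip
\nit{\bf One round.} Put $L=(a_0N^4/\rho T)^{1/2}$, so that $L\rho\le N^CT^{-11/2}$. A round consists of the following operations, with large multiplications split into gates (G2).
\begin{enumerate}
\item Apply a mass gate to every coordinate, with $\mu=1/(T^2\tau)$. The number $\tau$ is defined below.
\item Test that all work bits are $0$, and that each register holds a valid value.
\item Run the routine of each signal.
\item Multiply each $\xi_j$ by $e^{2\pi\ii\alpha_j}$, and update the registers one at a time.
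\end{enumerate}
Operations 2 and 4 use reversible circuits that clean their work bits \cite{Be}. During them, every bit is a function of a single register. A legal run of the bits therefore joins, within $2N$ steps, one periodic sequence of $MN$ steps. We call it {\it the cycle}.

The routine of a signal $Z$ with target $j$ is as follows. If $Z$ is a shear, multiply its source $\xi_i$ by $L$ at the beginning and by $L^{-1}$ at the end. For $l=1,\dots,m$, write $\zeta_{\sigma(l)}=e^{2\pi\ii x/Q}$ and perform
$$
\mathrm{Rot}_j(g-x),\quad\mathrm{Align},\quad\mathrm{Rot}_j(-g),\quad\text{a signal gate},
$$
followed by the inverses of the first three operations in reverse order.

Align multiplies $\xi_j$ by $e^{2\pi\ii n(\alpha'-\alpha_j)}$, where $\alpha'=0,\,2\alpha_i,\,-2\alpha_i$ for $Z_j=c,\,cz_i^2,\,c\bar z_i^2$ respectively. Modulo $2\pi$ this angle is a linear combination of register bits, so no work bit is needed. The signal gate is $F^{k+1}S_Z^wF^{-k}$, where $k$ is the number of steps since the first signal gate of the routine. We take $w=a_0\rho/T$ for a translation and $w=N^{-4}$ for a shear. All shear routines are given the same length.

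\subsection{The slow motion and self-simulation}

Along the cycle, let $\Theta_j$ be the product of the multipliers applied so far to $\xi_j$. Thus $\Theta_j=e^{2\pi\ii n\alpha_j}$ at the start of round $n$. Let $\tau\in[1,N]$ be the sum of $|\Theta_j|^{-2}$ over the steps of a round. It does not depend on $j$. Define {\it slow coordinates} and a unit of action by
$$
\xi_j=\rho\,\Theta_jz_j,\qquad\eta_j=\frac{\rho\,p_j}{T\tau\,\overline\Theta_j},\qquad E=\frac{\rho^2}{T\tau}.
$$
Action divided by $E$ is called {\it slow action}. We write $(z_n,p_n)$ for the slow state at the start of round $n$. A change of size $1$ in every generating function changes the slow action of a slot by at most
\begin{equation}\label{amp}
TN/E\le N^2T^{22}.
\end{equation}

Rotations commute with $F$. Hence, inside a routine, the signal gates applied so far act on $(z,p)$ exactly like the single map
\begin{equation}\label{partial}
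S_Z^w,\qquad w=\frac{a_0}T\sum_{l\ \rm done}\zeta_{\sigma(l)},
\end{equation}
placed at the first signal gate. Correct the amplitude of the last signal gate, by an amount depending on $n$, so that the final value of $w$ is exactly $u_a(n/T)/T$. We call the resulting system {\it ideal}. By (\ref{phasor}), its generating functions differ from $h^0$ by less than $\eps T^{-23}$ in $C^{10}$.

In slot $s$, divide the coordinates into {\it blocks} of four by a fixed rule. The main block contains coordinate $1$, listed first, and the coordinates of gate $s$. On the other blocks gate $s$ acts as the identity gate. We use a control $u^\lambda(t-s)$ on each block, and put $u_a=0$ for signals joining different blocks.

An ideal round is then a product of block maps $\Phi_u$. Its slow action is the sum of their actions, since both are primitives of the same map and vanish on the orbit starting at $z=p=0$. At most one signal $a$ of a block is on at a time, and
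$$
\Phi_u=\Psi'_a\circ S_{Z_a}^{u_a/T}\circ\Psi_a ,
$$
where $\Psi_a$ and $\Psi_a'$ are linear and act separately on each coordinate. This is a consistent discretization of (\ref{slow}) with step $1/T$. So the discrete flow, the discrete generating functions $W^T_b$ and the sums
$$
I^{T,e}=\frac1T\sum_{n}e(u(n/T),z_n,p_n)
$$
converge with their derivatives to the continuous ones, at the rate $O(1/T)$.

The trivial errors have exact discrete versions in $\cE$, modulo functions of $u$ alone:
$$
\partial^TY=T(Y\circ\Phi_u-Y),\qquad e^{*T}=\sum_a\pm u_a\,(p\cdot Z_a)\circ\Psi_a,
$$
with the signs of $e^*$. The sensitivity to $\partial^TY$ is the increment of $Y$ over the slot. Dilating $(z,p)$ rescales shears and translations in opposite directions and changes nothing else. So the sensitivity to $e^{*T}$, as a function of the endpoints $z,z'$, is
\begin{equation}\label{euler}
-(z\cdot\partial_z+z'\cdot\partial_{z'}-2)\,W_b^T .
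\end{equation}

Define $\cE_0^T$ by (\ref{E0}) with $e^{*T}$ in place of $e^*$, and give it a basis converging to that of $\cE_0$. By Proposition \ref{control}(b) and Brouwer's theorem, for each gate and each block $B$ we can choose $\lambda$ so that, for all legal bits $b$ of the block,
\begin{equation}\label{exact}
W^T_b=A_B+h^0_b+\Omega,\qquad I^{T,e}=\text{const}\quad(e\in\cE_0^T)
\qquad\text{as $K$-jets.}
\end{equation}
The constants do not depend on $b$, and $A_B=O(1)$. By the choice of $\delta$, $\Omega$ dominates the Taylor remainder, so
\begin{equation}\label{wall}
W_b^T\ge A_B+h^0_b\qquad\text{for }|\xi|,|\xi'|\le3\delta .
\end{equation}
This defines the functions $u_a$. Put $A_s=\sum_BA_B$.

\medskip
The circuits in $\mathrm{Rot}$ must evaluate $u_a$, which is defined in terms of the program. We now remove this circularity.

Let $\mathsf M$ be a Turing machine with query access to the register bits and to a table. Take for the circuit the reversible simulation of $\ell^{C_2}$ steps of $\mathsf M$ on the input $(\ell,a,l)$. A query is answered by running through all addresses and adding the entry to the answer when the address matches. The content of the table only decides whether certain gates (G1) are replaced by identities. Work bits are reused in this scan, so $D$ does not depend on the length of the table.

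Gates have names, such as ``the $l$-th signal gate of routine $a$'' or ``the Toffoli gate on bits $u,v,k$''. There are $\ell^{O(1)}$ names, again independently of the length of the table. The table stores $m$, the moduli and, for each name and block, the pulse amplitudes to $O(\ell)$ binary places. Its length therefore determines $N$ and the positions of all gates. These determine $T$, $\alpha$, the maps $\Phi_u$ and the parameters in (\ref{exact}), and we then fill in the table.

The program consists of nested loops of length $\ell^{O(1)}$. So the name of gate $s$ can be computed from $(\mathsf M,\ell,s)$ and the table in time $O_{\mathsf M}(\ell^{C_2-1})$, for an absolute constant $C_2$. The same bound holds for the arithmetic on $O(\ell)$-bit numbers that gives $n_0$, $\sigma$, $g$ and $\zeta_{\sigma(l)}$. Kleene's recursion theorem \cite{Ro} allows a machine to use its own description. It gives an $\mathsf M$ that performs this computation for the program built from $\mathsf M$. For large $\ell$ it halts in time. It queries only the mask digits on which $\zeta_{\sigma(l)}$ depends, as required for (M). The program is now defined.

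\subsection{Localization of minimizers}

\begin{lem}\label{apriori}
Consider a path over one slot that follows the cycle with $\|\xi\|\le\frac14$. If its slow action, for $h^0$ or for the ideal system, is at most $N^C$, then $\|z\|\le N^{C'}$ along it, and its slow jumps satisfy $\sum|\text{\rm jump}|^2\le N^{C'}/T$.
\end{lem}

\pf By (\ref{h0}) we have the bound on the jumps, and also $T^{-1}\sum|z_n|^2\le N^C$. In particular $\sum|\text{jump}|\le N^C$, and some $z_n$ is $O(N^C)$. As long as $\|z\|\le T^{1/10}$, the displacement within round $n$ is at most
$$
N^C(1+|z_n|^2)/T+2\sum_{\text{round }n}|\text{jump}| .
$$
Summing forwards and backwards gives the result. \qed

For a chain $h$, call a step {\it regular} if $h_s<c_1/4$. We say that $h$ is {\it confining} if:

\medskip
(R1) every regular step is a legal transition of size at most $\frac14$, and on it $h_s\ge N^{-C}h^0_{s,b}-T^{-40}$;

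(R2) $|h_s-h^0_{s,b}|\le T^{-40}$ on all legal transitions of size at most $r$.

\begin{lem}\label{local}
Let $h$ be confining, and let $\bar a$ be the infimum of the mean actions of periodic configurations.

(1) A finite segment with $k$ irregular steps has $\sum(h_s-\bar a)\ge kc_1/8-1$.

(2) A periodic configuration with regular steps that minimizes among those of its period has $\|\xi\|\le r/4$.

\nit In particular, a periodic ground state follows the cycle and has $\|\xi\|\le r/4$.
\end{lem}

\pf The configuration $\xi=0$ on the cycle has slow action at most some $B_0=N^C$ per slot. So $-T^{-40}\le\bar a\le B_0E/(TN)$. Call a slot of regular steps on the cycle {\it heavy} if its slow action exceeds $2B_0$, and {\it light} otherwise. By (R1), (\ref{amp}) and Lemma \ref{apriori}, $\|z\|\le N^C$ in a light slot. A point with $\|z\|\le N^C$ can be joined to $0$, in either direction, within half a slot at slow cost $N^C$: move by equal amounts at the first step of each round.

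(1) Take a maximal stretch of regular steps. Its first $2N$ steps and the incomplete slots at its ends contribute at least $-N^CE$ to $\sum(h_s-\bar a)$. Heavy slots contribute positively. The part from the first light slot to the last can be closed along the cycle with at most $N+2$ more slots, which contribute at most $N^CE$. A closed configuration has $\sum(h_s-\bar a)\ge0$. So the stretch contributes at least $-N^CE$, while an irregular step contributes at least $c_1/5$.

(2) Comparison with $\xi=0$ shows that some slot is light. A maximal run of $k$ heavy slots can be replaced by a path of slow action at most $kB_0+N^C$. Hence $k\le N^C$, and every slot has slow action at most $N^C$. By Lemma \ref{apriori}, $\|\xi\|\le N^CL\rho\le r/4$.

For the last assertion, apply (1) to many periods and then (2). \qed

Let $h^{\rm id}_s(z,z')$ be the least ideal slow action over slot $s$, among paths with $\|\xi\|\le r$ and slow endpoints $z,z'$.

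\begin{lem}\label{ideal}
If $h^{\rm id}_s(z,z')\le A_s+c_1/2$, then $(z,z')$ is a legal transition for gate $s$ of size at most $3\delta$, and $h^{\rm id}_s-A_s\ge N^{-C}h^0_{s,b}$.

On legal transitions of size at most $2r$, $h^{\rm id}_s$ is the sum of the functions $W_b^T$ over the blocks, and it is attained on the corresponding orbit $\gamma_0$. Any path $\gamma$ with the same endpoints has excess action at least $N^{-C}\min(1,\sup|\gamma-\gamma_0|^2)$, in slow units.
\end{lem}

\pf Take a path with slow action at most $A_s+c_1/2$. Lemma \ref{apriori} applies. If $\Delta_n$ is the sum of the jumps in round $n$, then
$$
z_{n+1}=z_n+\frac1T\sum_au_aZ_a(z_n)+\Delta_n+O(N^CT^{-3/2}).
$$
By (\ref{h0}), the definition of $\tau$ and the Cauchy--Schwarz inequality, the round has slow action at least
$$
(1-T^{-1})\frac T2|\Delta_n|^2+\frac{|z_n|^2}{2T}-N^CT^{-3/2}.
$$
Interpolate the $z_n$ linearly. The $L_u$-actions of the blocks of this path sum to at most $A_s+c_1/2+N^CT^{-1/2}$. By Proposition \ref{control}(c),(d), Property 3 and (\ref{wall}), each is at least $A_B-C/T$. So each is at most $A_B+2c_1/3$. By (d), every block stays in one of its tubes. This gives legality and the bound on the size.

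Now transport the zero section by the ideal gates. By (c), its images over the product of the tubes are graphs of differentials $dv_k$, with Hessians $O(N^C)$. Here $k$ counts steps, $v_0=0$, and $v_k$ is normalized by the action. Let $G_k$ be the induced map on positions at step $k$. The slow action of a step has Hessian at least $3T/4$ in its endpoint. Hence it is at least
$$
v_{k+1}(z^{k+1})-v_k(z^k)+\tfrac T4|z^{k+1}-G_k(z^k)|^2 ,
$$
where $z^k$ is the position at step $k$.

Write the endpoints of the slot as $b+\xi$ and $b'+\xi'$. Let $b+\bar\xi$ be the initial point of the transported orbit that ends at $b'+\xi'$. Compositions of the $G_k$ and their inverses are $N^C$-Lipschitz. Summing and using (\ref{wall}), the action is at least
$$
A_s+h^0_{s,b}(\bar\xi,\xi')+N^{-C}|\xi-\bar\xi|^2\ \ge\ A_s+N^{-C'}h^0_{s,b}(\xi,\xi').
$$
For the second part, repeat the argument with $v_0=p_0\cdot z$, where $p_0=O(r)$ is the initial momentum of $\gamma_0$. \qed

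\subsection{Averaging}

The controls vanish in a fixed neighborhood of the integers. Let $\chi_0$ be a smooth function that passes from $0$ to $1$ within that neighborhood of $0$, and put $\omega(t)=\chi_0(t-s)-\chi_0(t-s-1)$. Continue the orbits $\gamma_0$ of Lemma \ref{ideal} to the support of $\omega$.

\begin{lem}\label{average}
For each gate $k$ of the program, let $\Pi_{k,b}(\xi,\eta)$ be a polynomial of degree at most $18$ with coefficients bounded by $1$, which has degree at most $110$ as a function of the bits $b$. Then there are errors $f_B\in\cE$ of size $O(T^{23})$ such that, along $\gamma_0$,
$$
\frac1E\sum_n\omega\Big(\frac nT\Big)\sum_{k\in\,{\rm round}\ n}\Pi_{k,b}(\xi,\eta)
=\frac1T\sum_n\omega\Big(\frac nT\Big)\sum_Bf_B(u,z_n,p_n)+{\rm const}+O\Big(\frac{N^C}T\Big)
$$
in $C^{10}$ with respect to the endpoints. The constant is the same for all legal transitions. For each coordinate $j$, $\pr_jf_B$ does not depend on the slot.
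\end{lem}

\pf It suffices to treat one gate, one monomial, and one character $\chi=(-1)^{\text{sum of at most 110 bits}}$. Let $\nu\in\Z^D$ be the weight of the monomial under rotations: $\xi_j$ and $\eta_j$ count $e_j$, and their conjugates count $-e_j$.

The slow state at this step is obtained from $(z_n,p_n)$ by the completed part of the round, then possibly an unfinished signal (\ref{partial}), then flights. Expanding in $w$ and $\bar w$, we get $N^C$ sums of the form
\begin{equation}\label{term}
\sum_n\chi\cdot\prod_j(\Theta_j/|\Theta_j|)^{\nu_j}\cdot(\text{at most 18 factors }\zeta_{\sigma(l)}^{\pm1})\cdot\psi(n).
\end{equation}
The controls are $C^{J+1}$ and $\Phi_u$ is within $O(1/T)$ of the identity. So, for $i\le J$, the $i$-th differences in $n$ of $\psi$ and of its endpoint derivatives are $O(N^C\mathfrak aT^{-1-i})$. Here $\mathfrak a\le T^{22}$ is $T^2\rho^{-2}$ times the product of the sizes of the factors of the monomial:
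$$
\begin{array}{l|cccc}
&\xi\text{ (source)}&\eta\text{ (source)}&\text{other }\xi&\text{other }\eta\\\hline
\text{part without }w&L\rho&\rho/LT&\rho&\rho/T\\
\text{part with }w&\rho/LT^2&\rho/LT^2&\rho/T&0
\end{array}
$$
While the source is being magnified or restored, $L$ is replaced by a smaller number and there is no unfinished signal.

Terms with $\mathfrak a\le N^C/T$ are negligible. Call a factor {\it large} if it is the part without $w$ of the source position, and {\it small} otherwise. A non-negligible term has two small factors and no large one, or one small and at most two large, or at most four large and no small one.

We use the following remark twice. Suppose that the coefficient of $\psi$ is a product of mean zero functions of $J$ distinct low digits and of a factor independent of these digits. Summation over these digits kills polynomials in $n$ of degree less than $J$. By Taylor's formula on a bundle, it therefore gains a factor $T^{-\theta J}$.

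\step{Step 1: masks.} Fix $n_0$ and the coin digits. The phases and phasors in (\ref{term}) then depend on at most $19J$ mask digits. If $\chi$ is as in (M), the remark shows that the sum is negligible. In all other cases $\chi$ is a function of at most $111$ registers, multiplied possibly by the sign of an open output bit.

\step{Step 2: coins.} In a routine, split (\ref{term}) according to the value of $(\sigma,g)$. For a fixed value, the coefficient of $\psi$ depends on at most $110+19J$ coin digits. Expand the indicator of that value in the characters of $\Z/q\times(\Z/2)^{\log_2Q}$. A nontrivial character involves all $J'$ digits of some group, so the remark applies to it. There are $qQ\le T$ characters. We may therefore replace $(\sigma,g)$ by uniform random variables independent of $n$, and take the expectation.

Average first over $g$. During $\mathrm{Rot}_j(g-x)$ and its inverse, the open bit and the partial rotation depend only on $g-x$, which is uniform and independent of $\sigma$. They contribute a constant. During Align and its inverse, the average is zero unless $\nu_j=0$. From $\mathrm{Rot}_j(-g)$ to its inverse, the contribution is a constant times $\zeta_{\sigma(l)}^{-\nu_j}$.

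Next average over $\sigma$. A non-negligible term has at most two small factors. So it contains powers of at most three phasors, and every subset of their exponents has its sum in $[-2,2]$. By $3$-transitivity, the expectation is a polynomial in the sums $\sum_l\zeta_l^i$, $|i|\le2$. By (\ref{phasor}), it is a polynomial in $u_a(n/T)$ up to a negligible error.

\step{Step 3: frequencies.} What remains is the product of three factors: a bounded function of $n$ with period $M'$ as in (\ref{dioph}), an exponential $e^{2\pi\ii n\alpha\cdot\nu'}$, and a sequence as smooth as $\psi$. Here $\nu'=\nu$, except between Align and its inverse, where $\nu_je_j$ is replaced by $0$ or $\pm2\nu_je_i$. In all cases $|\nu'|_1\le36$.

If $\nu'\ne0$, sum by parts $J$ times along progressions of step $M'$. Each time gains $T^{-4/5}$, so the term is negligible. If $\nu'=0$, the same argument replaces the periodic function by its mean. This mean does not depend on the slot.

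\step{Step 4: the surviving terms.} The non-negligible, non-constant monomials with $\nu'=0$ are the following, up to conjugation.
\begin{itemize}
\item Quadratic monomials in one coordinate. The part without $w$ gives a constant times a quadratic form in that coordinate. The part linear in $w$ gives $u_a$ times a linear form in the target for a translation, and $u_a$ times a cubic form for a shear. The part quadratic in $w$ is independent of $(z,p)$ or negligible, except for $|\xi_j|^2$ at the target of a shear. That one gives $(c+c'u_a^2)|z_i|^4$.
\item Linear monomials in the target of a translation. They give $u_a$ times a linear form.
\item For a shear, $|\xi_i|^4$, $Z_j(\xi)\bar\xi_j$ and $Z_j(\xi)\bar\eta_j$. They give $u_a$ times a cubic form, and $(c+c'u_a^2)|z_i|^4$.
\end{itemize}
In the quartic terms, $c$ and $c'$ are $O(N^C)$. Every term involving two coordinates has a factor $u_a$, so it vanishes unless they lie in the same block.

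It remains to compose with the completed part of the round. On a block this is linear and coordinatewise, unless it contains the one signal that is on. In that case the present term has $u_a=0$. A quadratic form in one coordinate then becomes an element of $\cE$ plus a function of $u$, and $|z_i|^4$ changes by $O(1/T)$. This gives $f_B\in\cE$. The terms entering $\pr_jf_B$ involve only coordinate $j$ and the two translations with target $j$, so they do not depend on the division into blocks. \qed

\subsection{Renormalization}

Let $\cU$ be the set of chains that equal
$$
h^0_{s,b}+\varphi_{s,b}+\varphi'_{s,b}
$$
on legal transitions of size at most $r$, and $+\infty$ elsewhere, where
$$
\|\varphi_{s,b}\|_{C^{10}}\le\eps,\qquad\varphi_{s,b}\text{ has degree at most $100$ in }b,\qquad\|\varphi'_{s,b}\|_{C^{10}}\le\eps T^{-23}.
$$

\begin{lem}\label{renorm}
Suppose that $h\in\cU$ has a periodic ground state that runs $k$ times through the cycle. Then $M$ divides $k$, and some $\tilde h\in\cU$ has a periodic ground state that runs $k/M$ times through the cycle. Consequently, no chain in $\cU$ has a periodic ground state.
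\end{lem}

\pf We regard $h$ as a perturbation of the ideal system. This at most doubles $\varphi'$.

\step{Step 1: the new chain.} Let $h'_s(z,z')$ be the least slow $h$-action over slot $s$ with slow endpoints $z,z'$. By (\ref{amp}), $|h'_s-h^{\rm id}_s|\le\eps T^{23}$. By Lemma \ref{ideal} and (\ref{exact}), the chain $h'_s-A_s$ is confining. The ground state of $h$ gives a periodic ground state of $h'$ with $kN$ steps. By Lemma \ref{local}, it follows the cycle and has $\|\xi\|\le r/4$. In particular $M\mid k$.

\step{Step 2: the first variation.} Consider legal transitions of size at most $2r$. By Lemma \ref{ideal}, the $h$-minimizer lies within $T^{12}\sqrt\eps$ of $\gamma_0$, and the Hessian of the ideal action at $\gamma_0$ is at least $T^{-2}$. The number of variables, and the derivatives of the ideal action up to order $13$, are bounded by absolute powers of $T$. So, if $C_1$ is large, the minimizer is unique and nondegenerate, and $h'_s$ is $C^{10}$.

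Let $\Pi$ be the Taylor polynomial of degree $9$ of $\varphi+\varphi'$ at $0$, and let $\Gamma_s=E^{-1}\sum\Pi(\gamma_0)$, summed over the steps of the slot. We claim that
\begin{equation}\label{first}
\|h'_s-h^{\rm id}_s-\Gamma_s\|_{C^{10}}\le N^C\eps T^{22}r^{10}+\eps^2T^{C_3}\le\eps T^{-25}.
\end{equation}
The exponent $C_3$ is absolute, and we choose $C_1$ so that the last inequality holds.

The $10$-jet of a nondegenerate critical value at given endpoints depends only on the $10$-jet of the functional at the critical path. So, at these endpoints, we may replace $\varphi+\varphi'$ by its Taylor polynomial $\widehat\Pi$ of degree $10$ at the minimizer. For this smooth perturbation, the implicit function theorem gives the first variation $E^{-1}\sum\widehat\Pi(\gamma_0)$, with remainder $\eps^2T^{C_3}$ in $C^{10}$. The $i$-th derivatives of $\widehat\Pi-\Pi$ are $O(N^C\eps r^{10-i})$. In the coordinates $\xi$, all endpoint derivatives of $\gamma_0$ up to order $10$ are $O(N^CL\rho)\le r$. With (\ref{amp}), this proves (\ref{first}).

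\step{Step 3: computing $\Gamma_s$.} By (\ref{amp}), the contribution of $\varphi'$ is $O(N^C\eps/T)$. For the contribution of $\varphi$, express $\xi'$ through $(\xi,\eta)$. This at most doubles the degree and involves at most three more bits, so Lemma \ref{average} applies.

Replacing $\omega$ by the indicator of the slot changes both sides of that lemma by boundary terms. Near an integer time all controls vanish. So the boundary term there is a polynomial in the state $(z,p)$ at that time, and it enters the two adjacent slots with opposite signs.

For large $T$, we can write uniquely
$$
\pr_jf_B\in\pr_j(\partial^TY_j+\lambda_je^{*T})+\mathcal C .
$$
The form $Y_j$ and the number $\lambda_j$ do not depend on the slot. If $j(B)$ is the first coordinate of $B$, then
$$
f_B-\partial^T\sum_{j\in B}Y_j-\lambda_{j(B)}e^{*T}\in\cE_0^T .
$$
By (\ref{exact}), the sensitivity to this difference is constant up to $O(\eps T^{24}r^{K-11})$ in $C^{10}$.

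On a block other than the main one, $W_b^T=A_B+\frac12|z'-z|^2$ up to terms of order $K$. So (\ref{euler}) is constant to order $K-2$ there, and we may replace $\lambda_{j(B)}$ by $\lambda_1$ with the same error. On the main block $j(B)=1$. Altogether,
\begin{equation}\label{Gamma}
\Gamma_s=\mathcal Y_{s+1}(z',p')-\mathcal Y_s(z,p)-\lambda_1(z\cdot\partial_z+z'\cdot\partial_{z'}-2)h_s^{\rm id}+{\rm const}+\tilde\varphi_{s,b},
\end{equation}
where $\|\tilde\varphi_{s,b}\|_{C^{10}}\le N^C\eps/T$. The $\mathcal Y_s$ are polynomials of bounded degree, $N$-periodic in $s$. Their coefficients and $\lambda_1$ are $O(\eps T^{24})$.

Each coordinate of $\gamma_0$, at any step, depends on the endpoints of at most two blocks. A monomial of degree $9$ therefore depends on at most $72$ bits of the endpoint $z$. The same holds for the boundary terms and the other explicit terms of (\ref{Gamma}). Hence $\tilde\varphi_{s,b}$ has degree at most $72$ in $b$.

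\step{Step 4: changing coordinates.} Dilate $(z,p)$ by $1+\lambda_1$, with the corresponding change in the unit of action. Then conjugate the maps generated by $h'_s$ by the time-one Hamiltonian maps of the $\mathcal Y_s$, with the sign that removes the first two terms of (\ref{Gamma}). Let $\tilde h_s$ be the new generating functions, restricted to legal transitions of size at most $r$.

These changes remove the first three terms of (\ref{Gamma}), up to $O(\eps^2T^{50})$. They multiply the bound (\ref{first}) by at most $N^C$, because the $10$-jet of the new generating function depends smoothly on the $10$-jet of the old one at the corresponding point. Also $\|h_s^{\rm id}-A_s-h^0_{s,b}\|_{C^{10}}\le N^Cr^{K-10}$ by (\ref{exact}). So $\tilde h\in\cU$, with $\tilde\varphi$ in the role of $\varphi$.

Finally, compare $\tilde h$ with the restriction of $h'$ to transitions of size at most $r$. For each period, both have minimizers. By Lemma \ref{local}(2), these satisfy $\|\xi\|\le r/4$, so they are orbits. The conjugacy takes each of them to a periodic orbit of the other chain with the same action, up to the change of unit and the subtracted constants. Hence the minimal actions correspond for every period, and $\tilde h$ has a ground state with $kN$ steps. \qed

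\nit{\bf Proof of Theorem \ref{main}.} Fix $\ell$ so large that all the above holds.

\step{Step 1: a time-periodic potential.} For each gate $s$ and legal $b$, choose a smooth path $z_b(t)$, $s\le t\le s+1$, from $b$ to its image, constant near the ends. We move only the main block, so the paths can be kept a fixed distance apart. On the tube $\|z-z_b(t)\|\le r^{1/2}$, put
$$
U(t,z)=\ddot z_b\cdot(z-z_b)-\tfrac12|\dot z_b|^2+\sum_BU_B\big(t-s,(z-z_b)_B\big).
$$
Here $U_B$ is given by Lemma \ref{pot} for the single point $0$ and the jet of $h^0_b+\Omega$ on the block $B$. In the variable $\xi=z-z_b$, the Lagrangian $\frac12|\dot z|^2+U$ is $\frac12|\dot\xi|^2+\sum U_B$, plus a total derivative with zero boundary values.

Extend $U$ smoothly with compact support. Then add a large multiple of a smooth nonnegative function that vanishes exactly on the closed tubes of radius $r^{2/3}$ and equals $1$ for large $z$. If the multiple is large enough, every path over $[s,s+1]$ with action at most $1$ stays in one tube of radius $r^{1/2}$.

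By Property 3, as in Lemma \ref{ideal}, the least actions over the intervals $[s,s+1]$ form a confining chain. On legal transitions of size at most $2r$, the minimizers are unique and nondegenerate, and the least action is within $N^Cr^{K-10}\le\frac12\eps T^{-23}$ of $h^0_{s,b}$ in $C^{10}$.

\step{Step 2: the torus.} Let $d=2D+1$ and $x=(x_1,x')$. For small $\vartheta>0$, put
$$
t=Nx_1,\qquad z=Nx'/\vartheta,\qquad V_0(x)=-\vartheta^2U(t,z),\qquad\epsilon_0=\vartheta^3 .
$$
Since $U$ is $N$-periodic in $t$ and constant for large $z$, $V_0$ is a smooth function on $\T^d$. Let $V$ and $P$ be as in the theorem. From now on constants may depend on $N$ and $U$, but not on $\vartheta$.

By Property 1, the first integrand in Property 2 is $\frac12|\dot x-P|^2+O(\vartheta^2)$. Any two points can be joined in time $1/\vartheta$ with velocity $P+O(\vartheta)$. So every segment of an orbit of the Mather set has action at most $C\vartheta$. Also $|\ddot x|=O(\vartheta)$. Suppose that $|\dot x-P|=w$ at some time, with $w/\vartheta$ large. Then $|\dot x-P|\ge w/2$ for a time of order $w/\vartheta$, which gives $w^3/\vartheta=O(\vartheta)$. Thus $|\dot x-P|=O(\vartheta^{2/3})$ on the Mather set. It contains no equilibrium, and its orbits are graphs $z(t)$ with $\vartheta|\dot z|\le\vartheta^{1/2}$.

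\step{Step 3: conclusion.} On such graphs, $N\vartheta^{-2}$ times the Jacobi action has the Lagrangian
$$
\vartheta^{-2}\Big(\sqrt{2(\overline H_V(P)-V)}\,\sqrt{1+\vartheta^2|\dot z|^2}-P_1-\vartheta P'\cdot\dot z\Big)
={\rm const}+\tfrac12(1+o(1))|\dot z|^2+U+o(1)
$$
as $\vartheta\to0$, uniformly in $V$ and $P$. For bounded $\dot z$ the convergence is in $C^{10}$.

Let $h_s$ be the least action of such graphs over $[s,s+1]$. For small $\vartheta$, Step 1 shows that $h$ is confining. By nondegeneracy and the implicit function theorem, its restriction to legal transitions of size at most $r$ belongs to $\cU$, with $\varphi=0$.

By Property 2, closed curves have nonnegative Jacobi action, and a periodic orbit in $\widetilde{\mathcal M}_{P,V}$ has Jacobi action zero. Such an orbit would give a periodic ground state of $h$. By Lemma \ref{local}, this would be a periodic ground state of a chain in $\cU$, contradicting Lemma \ref{renorm}. This proves (1).

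Along any orbit of the Mather set, the Jacobi action of segments is bounded. By Lemma \ref{local}(1), the orbit has only finitely many irregular steps. So $x'$ stays bounded on its lift to $\R^d$. By Property 1, $\partial\overline H_V(P)\subset\R e_1$ throughout the ball, which proves (2). \qed

\section{Appendix}

Here we write $\C^4=\R^8$, with real coordinates $x_1,\dots,x_8$. Let $\cJ$ be the space of $K$-jets of functions at the points $(b,0)$, $b\in\cB$, modulo a common constant.

\medskip
\nit{\bf Proof of Lemma \ref{pot}.} The covectors $(v,Bv)$, with $B$ symmetric, are dense in $\R^{16}$. So the functions $f(\xi+Bp)$, with $f$ a polynomial, span all polynomials in $(\xi,p)$. For some $k$, generic $B_1,\dots,B_{k-1}$ therefore suffice in degrees at most $K$. Choose them near $(i/k)\,\mathrm{Id}$, and put $B_0=0$, $B_k=\mathrm{Id}$ and $t_i=i/k$.

On $(t_{i-1},t_i)$, let $G=e^{\chi(t)S_i}$, with $\chi\ge0$ a bump function and $S_i$ symmetric. By the inverse function theorem, we can choose $S_i$ so that $\int G^{-2}dt=B_i-B_{i-1}$. The potential $\frac12\xi\cdot\ddot GG^{-1}\xi$ has the orbits
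$$
\xi(t)=G(t)\Big(\xi+\int_0^tG^{-2}ds\;p\Big),
$$
so its time-one map is $F$.

Choose a polynomial potential that agrees with this one to order $K+2$ at each $b$. A variation $\delta U$ changes the generating function by $\int\delta U(t,z(t))\,dt$. Polynomial variations concentrated near the times $t_i$ produce all $K$-jets, independently at the different points $b$. The inverse function theorem gives the family. At the center $DX_t(b)=G(t)$, which is invertible. \qed

Fix $c_0$ small, and let $\phi_t^*$ be the flow of Lemma \ref{pot} for the jets $W^*$. Polynomials in the positions at the times $t_i$ still span $\cJ$.

An {\it elementary map} is a map $x_1\mapsto x_1+f(x_2,\dots,x_8)$, in any orthonormal coordinates, with $f$ a polynomial. Products of these include all translations and $SL_8$. A {\it frame} is some $\phi^*_{t_i}$ followed by finitely many elementary maps and polynomial kicks.

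\begin{lem}\label{span}
Let $\Pi$ be a linear map from a finite-dimensional space $\cE'$ to the polynomials in $(x,p)$ without constant term. There are finitely many frames $\gamma$ such that the maps $e\mapsto\Pi_e\circ\gamma$ positively span $\mathrm{Hom}(\cE'/\ker\Pi,\cJ)$.
\end{lem}

\pf Otherwise there are linearly independent $\Pi_i$ in the image, and linearly independent $l_i\in\cJ^*$, with $\sum l_i(\Pi_i\circ\gamma)\ge0$ for all frames. Let $n$ be the largest degree of the $\Pi_i$, and let $\Pi_i^{(n)}$ be their parts of degree $n$.

Replace $\gamma$ by $\gamma+a$, with $a\in\R^{16}$. The $l_i$ kill constants, so the result is a nonnegative polynomial in $a$ of degree at most $n-1$. Its part of degree $n-1$ is $\sum\nabla\Pi_i^{(n)}(a)\cdot l_i(\gamma)$. This is nonnegative and changes sign with $\gamma$, so it vanishes. Fix $a$ with some $\nabla\Pi_i^{(n)}(a)\ne0$. We get functionals $l'_k,l''_k$, not all zero, with
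$$
\sum_kl'_k(x_k\circ\gamma)+l''_k(p_k\circ\gamma)=0\qquad\text{for all frames }\gamma .
$$

The pairs $(A,A^{-T})$, $A\in SL_8$, span all pairs of matrices. So $l'_k(x_j\circ\gamma)=l''_k(p_j\circ\gamma)=0$ for all $j$ and $k$. Composing with elementary maps and kicks, we see that $l_k'$ and $l_k''$ kill every polynomial in the position at each time $t_i$. These span $\cJ$, a contradiction. \qed

A {\it rest} is an interval on which $u=0$. A {\it scheme} is a finite concatenation of pieces of controls, instantaneous diffeomorphisms and kicks. Paths, actions, $X_t$ and $W_b$ make sense for schemes. A compact family of schemes is {\it tight} if (c) and (d) of Proposition \ref{control} hold. We discard constants added to the action of all paths.

We say that an approximation of a family is {\it stable} if the following hold uniformly in the parameter. The flows and their actions converge in $C^{K+2}$ near the orbits under consideration. Paths satisfying the action bound in (d) subconverge to paths of the limit scheme, without increase of the action in the limit. Within an inserted piece of vanishing duration, positions are read in coordinates moving with that piece. By compactness, stable approximations of a tight family are eventually tight.

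Two examples will be used repeatedly. First, an instantaneous product of flows of signals may be run in a time tending to zero. This is stable because $L_u\ge0$ and the drift of a path in the moving coordinates tends to zero.

Second, consider a control using only translations, and let $(z_0(t),p_0(t))$ be its orbit from the origin. With $z=z_0+y$,
\begin{equation}\label{galileo}
L_u=\tfrac12|\dot y|^2+\tfrac12|y|^2+\tfrac d{dt}(p_0\cdot y)+\text{a function of }t .
\end{equation}
So this control is variationally identical to a rest followed by a translation of phase space.

\begin{lem}\label{loops}
Let $\cE'\subset\cE_0$ be a nonzero subspace. There is a nonzero $\Pi$ as in Lemma \ref{span} with the following property. For $w>0$ there are piecewise constant controls, using one signal at a time, whose durations tend to $0$, whose flows tend to the identity, and whose sensitivities to $e\in\cE'$ tend to $w\Pi_e$ modulo constants. Only their amplitudes depend on $w$, and they do so continuously. Inserting them in the middle of a rest of a compact family of controls is a stable approximation.
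\end{lem}

\pf Let $n\to\infty$.

\step{Case 1.} Some $e\in\cE'$ has $e'_a\ne0$. Use $u_a=\sqrt w\,n$ and then $u_a=-\sqrt w\,n$, each for the time $\frac12n^{-2}$. Then $\Pi_e=e'_a$. Since $\int|u|\to0$, the insertion is stable.

\step{Case 2.} All $e'_a$ vanish, and some $e$ has $k_j\ne0$. Translate $z_j$ by $w^{1/3}n$ in the time $n^{-10}$, rest for the time $n^{-3}$, and translate back. Then $\Pi_e=4k_j\,\mathrm{Re}\,z_j$. Stability follows from (\ref{galileo}).

\step{Case 3.} All $e_a'$ and $k_j$ vanish. Flows together with their sensitivities are generated by pairs $\hat A=(A,A')$ of polynomials modulo constants, where $A'$ depends linearly on $e$. The bracket is
$$
[\hat A,\hat B]=\big(\{A,B\},\ \{A,B'\}+\{A',B\}\big).
$$
Let $\hat H_0$ be the pair of a rest, and $\hat Z_a=(p\cdot Z_a,e_a)$.

Let $\mathfrak h$ be the smallest space that contains the $\hat Z_a$ of the translations and is invariant under $[\hat H_0,\cdot]$. It consists of pairs of linear functions, is a direct sum over the four complex coordinates, and projects onto all linear functions. By Kalman's criterion for linear systems, translation controls of any short duration $\Delta t$ realize a rest of that duration followed by $\exp\hat X$, for any $\hat X\in\mathfrak h$. The amplitudes can be taken linear in $\hat X$, with one signal on at a time.

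\medskip
\nit{\bf Claim:} there is a pair $(0,\Pi)\ne0$ of the form $[\hat X_1,[\hat X_2,\hat Z_a]]-\hat X_3$, with $\hat X_i\in\mathfrak h$ (possibly zero) and $a$ a shear.

\medskip
Suppose not, and fix $e\in\cE'$. Then $\mathfrak h$ is the graph of a linear map $\mathcal D$ on linear functions, acting coordinatewise, and all the double brackets lie in $\mathfrak h$. So for $\hat A=\hat H_0$ or $[\hat X_2,\hat Z_a]$, and all linear $X$,
\begin{equation}\label{deriv}
\{X,A'\}=\mathcal D\{X,A\}-\{\mathcal DX,A\}.
\end{equation}
Split $\mathcal D$ into its skew and symmetric parts for the Poisson pairing. By (\ref{deriv}), the symmetric part commutes with $\{\cdot,A\}$ for all these $A$. They include the lifts of the linear fields $\dot z_j=cz_i$ and $\dot z_j=c\bar z_i$, which generate $sl_8$, and $H_0$, which exchanges positions and momenta. So the symmetric part is a scalar.

Thus $\mathcal D$ is the restriction of a derivation $\{Y,\cdot\}+\lambda(\deg-2)$. Subtract the corresponding trivial error from $e$. Then $\mathcal D=0$, and (\ref{deriv}) gives $A'=0$. This says that $e_{0,j}=0$ and that $\{X_2,e_a\}=0$ for all linear $X_2$, so the difference is zero. Hence $e$ is trivial, and so $e=0$. This contradicts $\cE'\ne0$ and proves the claim.

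By the commutator and product formulas, $\exp w(0,\Pi)$ is a limit of words in $\exp\mathfrak h$ and $\exp\R\hat Z_a$. These words lie in a finite-dimensional Lie group. If $z_i$ is the source of $a$, each word acts as a diffeomorphism together with a kick by a linear function plus a quadratic function of $z_i$. This kick tends to zero. The preceding rest costs at least $c|z|^2$, and the remaining action is nonnegative. So inserting the words instantaneously is stable.

Now fix a word, and replace each $\exp\hat X$ by a translation control of duration $\Delta t$. By (\ref{galileo}), this amounts to inserting short rests. Let $R$ be the total displacement of a path during these rests. The sum of the kicks changes by $O((1+|z|+R)R)$, while the rests cost at least $cR^2/\Delta t$. So this is stable as $\Delta t\to0$. Finally, run the shears in a short time. \qed

\nit{\bf Proof of Proposition \ref{control}.} Put $\cE^0=\cE_0$. Let $\Pi^i$ be given by Lemma \ref{loops} for $\cE^i$, and put $\cE^{i+1}=\ker\Pi^i$, until this space is zero. Choose frames for all the $\Pi^i$ by Lemma \ref{span}.

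\step{Step 1: prescribing the jets of $W_b$.} Start with the family of Lemma \ref{pot} near $W^*$. At the times $t_i$, insert the moves of each chosen frame followed by their inverses.

At the end, append a product of elementary maps that sends each $b$ to $\beta(b)$ and is tangent there to a translation to order $K+1$. To find it, take coordinates in which $x_1$ separates $\cB$ and $x_2$ separates $\beta(\cB)$. Correct $x_2$ by a polynomial in $x_1$, and then the other coordinates by polynomials in $x_2$.

By the product formula, approximate the continuous motion by rests alternating with polynomial kicks. Include short rests at both ends and at each frame. Call $\psi$ {\it simple} if it is a positive multiple of $x_1+f(x_2,\dots,x_8)$ in some orthonormal coordinates, with $f$ a polynomial. Every polynomial is a sum of simple ones, and
$$
\tfrac12(\epsilon\psi+\epsilon^{-1})^2=\psi+{\rm const}+O(\epsilon^2).
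$$
So we may assume that all kicks have the form $\frac12\psi^2$ with $\psi$ simple.

These approximations are also $C^1$ in the parameter. After reparametrizing, the jets of $(W_b)$ again equal the parameter near $W^*$. The matrices $DX_t(b)$ remain invertible, the points $X_t(b)$ remain distinct, and the frames still span positively. Let $C_0$ exceed by $1$ a bound for the derivatives of order $K+1$ of the $W_b$ near $0$.

\step{Step 2: making the orbits global minimizers.} Take the parameter $W^*$. The orbits from the points $(b,0)$ have the same action $A$. By Property 3 and the term $\Omega$, each is a strict local minimizer among all paths with free endpoints.

A path with action at most $A$ is bounded, and is uniformly $\frac12$-H\"older during rests. At closely spaced times in the rests, insert two kicks $\frac12f_1^2$ and $\frac12f_2^2$. Each $f_k$ is smooth and constant along one direction. It vanishes near the lines in that direction through the points $X_t(b)$, and is large away from them. For two generic directions, the two families of lines meet only at these points.

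In this way we force all paths with action at most $A$ into arbitrarily thin neighborhoods of the orbits, without changing anything near the orbits. They are then the only paths with action at most $A$. By compactness, for each small $\delta$ there is $c_1>0$ such that the family is tight on a small ball of parameters. This ball fixes the radius of $\Lambda$.

Replace each $f_k$ by a simple polynomial that is $C^{K+3}$-close to it on a large ball. This is stable, since all kicks are nonnegative.

\step{Step 3: using signals only.} Consider a kick $\frac12\psi^2$ with $\psi=c(x_1+f)$. Let $G$ be the elementary map defined by $f$, followed by
$$
\mathrm{diag}\big(cn,(cn)^{-1/7},\dots,(cn)^{-1/7}\big).
$$
Replace the kick by $G$, a rest of duration $n^{-2}$, and $G^{-1}$. In the original coordinates, the potential of this rest tends to $\frac12\psi^2$, and a path of bounded action moves by $O(n^{-6/7})$. So the replacement is stable. Here and below, the time needed is taken from a rest.

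The signals generate the Lie algebra of all divergence-free polynomial fields on $\R^8$. Indeed, brackets of translations with shears generate $sl_8$. The homogeneous divergence-free fields of each degree form an irreducible $sl_8$-module, and $[x_1^2\partial_2,x_2x_1^k\partial_3]=x_1^{k+2}\partial_3$.

By the commutator and product formulas, every diffeomorphism in our scheme is therefore a limit, with derivatives on compact sets, of products of flows of signals. The amplitudes depend continuously on the parameter. Make these replacements, and then run each product in a short time. We obtain a tight family of piecewise constant controls with one signal on at a time.

\step{Step 4: prescribing the sensitivities.} Now let $\lambda\in\Lambda$ include the desired jets of the sensitivities. We proceed by descending induction on $i$. Suppose that the sensitivities to $\cE^{i+1}$ are close to the desired ones.

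By Lemma \ref{span}, there are positive weights $w_\gamma(\lambda)$, continuous in $\lambda$, such that adding $\sum w_\gamma\Pi^i\circ\gamma$ corrects the sensitivities on a complement of $\cE^{i+1}$ in $\cE^i$. Insert the controls of Lemma \ref{loops}, with these weights, in the rests at the frames. This preserves tightness. It changes the $W_b$ and the sensitivities to $\cE^{i+1}$ as little as we wish. After finitely many stages, the data are uniformly as close to $\lambda$ as we wish.

Finally, replace each constant pulse by a pulse as in (a) that is close to it in $L^2$, with a uniform bound. The signals grow at most quadratically and the action controls $\int|z|^2dt$. So paths of bounded action are bounded, and this last approximation is stable too. \qed

\end{document}
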